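# Rosenberg's odd-order conjecture holds in all large dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any finite group of odd order. We prove that, in all but finitely many dimensions, a closed manifold with fundamental group $G$ admits a metric of positive scalar curvature if and only if its universal cover does. Thus the Gromov–Lawson–Rosenberg conjecture holds for $G$ in all large dimensions, in both the spin and the non-spin case. We prove corresponding results for a large class of infinite groups. The main step shows that the complex bordism of the classifying space of any finite group is finitely generated over $MU_*$ modulo manifolds of positive scalar curvature.

## 1. Introduction

We call a closed smooth manifold *psc* if it admits a metric of positive scalar curvature. Rosenberg made the following conjecture in 1986 [R], [H2, Conjecture 1.2].

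**Conjecture.** Let $M$ be a closed connected manifold of dimension at least 5 whose fundamental group has odd order. If the universal cover $\widetilde M$ is psc, then so is $M$.

This is the Gromov–Lawson–Rosenberg (GLR) conjecture for groups of odd order, together with its non-spin counterpart.

### Previous results

Kwasik and Schultz [KS] reduced the conjecture to $p$-groups and proved it for groups with periodic cohomology. Botvinnik, Gilkey and Stolz [BGS] proved the GLR conjecture for all finite groups with periodic cohomology.

For elementary abelian groups of odd order, the conjecture holds for "atoral" manifolds, and hence in dimensions above the rank. This is due to Botvinnik–Rosenberg [BR] and Hanke [H1]. Hanke [H2] extended the result to all abelian groups of odd order for non-spin manifolds, and left the spin case as a conjecture.

For an arbitrary finite group, the known general theorem is stable. Let $B$ be a Bott manifold, that is, a simply connected spin 8-manifold with $\widehat A(B)=1$. Rosenberg and Stolz [RS] proved that if a spin manifold $M$ with finite fundamental group has vanishing Rosenberg index, then $M\times B^k$ is psc for some $k$. See [S4] for a survey.

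### New results

**Theorem A.** For every finite group $G$ of odd order there is an integer $n_0(G)$ with the following property. A closed connected manifold of dimension at least $n_0(G)$ with fundamental group $G$ is psc if and only if its universal cover is psc.

**Corollary B.** Let $G$ be any finite group. In all large dimensions, a closed connected manifold with fundamental group $G$ is psc if and only if its cover corresponding to a Sylow 2-subgroup is psc. In particular, the GLR conjecture holds in all large dimensions if the Sylow 2-subgroups of $G$ are cyclic or generalized quaternion.

Both results follow from the next theorem. Here $\underline E\Gamma$ is the classifying space for proper actions.

**Theorem C.** Let $\Gamma$ be a virtually torsion-free group with a cocompact model for $\underline E\Gamma$; for example, any finite group. There is an integer $n_0(\Gamma)$ such that the following hold for closed connected manifolds $M$ of dimension at least $n_0(\Gamma)$ with fundamental group $\Gamma$.

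1. If $M$ is stably almost complex and $\widetilde M$ is not spin, then $M$ is psc.
2. If $\Gamma$ has no element of order 2, $M$ is orientable and $\widetilde M$ is not spin, then $M$ is psc.
3. If $\Gamma$ has no element of order 2, $M$ is spin and $M\times B^k$ is psc for some $k$, then $M$ is psc.

By Stolz's stable theorem [S3], part 3 gives the GLR conjecture in large dimensions whenever the real Baum–Connes assembly map of $\Gamma$ is injective. Combined with the recent preprint [MWXYZ, Theorem 1.3], it says that $M$ is psc exactly when its Dirac class vanishes in $KO^\Gamma_*(\underline E\Gamma)$. The dimension bound cannot be replaced by 5, since Schick's counterexample [Sc] has dimension 5 and fundamental group $\mathbb Z^4\times\mathbb Z/3$.

We do not obtain an explicit value of $n_0(G)$. The conjecture remains open in the finitely many remaining dimensions, in particular for the toral classes.

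### Method

Davis and Pearson [DP] proved the GLR conjecture for cocompact Fuchsian groups. They split the homology of $B\Gamma$ into a part coming from the maximal isotropy groups and a part controlled by the finite-dimensional orbit space.

We apply this idea to a finite $p$-group $P$ by passing, as Quillen did [Q], to the action of a maximal torus on $U(d)/P$. The singular strata now overlap, so the Mayer–Vietoris sequence of [DP] is unavailable. Instead we remove the maximal elementary abelian isotropy one subgroup at a time, using Euler classes in the spirit of Duflot [Du]. At each step the classes removed are psc, and at the end the action is free.

This requires a uniform annihilation theorem, proved in §§3–4. The geometry is in §5, and the main theorems are deduced in §6.

### Results used

Besides [RS] and [BGS], stated above, we use the following. The notation in (iv) and (v) is fixed in §2.

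**(i) Lawson–Yau [LY].** A closed connected manifold with an effective smooth action of a compact connected nonabelian Lie group is psc.

**(ii) Stolz and Jung [S2], [F]; see [S4].** Let $M$ be closed and connected of dimension $n\ge5$, and let $u:M\to B\Gamma$ classify its universal cover. Let $ko_n^+(B\Gamma)$ and $H_n^+(B\Gamma)$ be the subgroups represented by spin, respectively oriented, psc manifolds. If $M$ is spin and $u_*[M]\in ko_n^+(B\Gamma)$, then $M$ is psc. The same holds if $M$ is oriented, $\widetilde M$ is not spin and $u_*[M]\in H_n^+(B\Gamma)$.

**(iii) Kwasik–Schultz [KS, Proposition 1.5].** A closed connected manifold of dimension at least 5 with finite fundamental group is psc if all its covers corresponding to Sylow subgroups are psc.

**(iv) Wilson [W].** For a finite complex $Y$, the map $BP^j(Y)\to BP\langle n\rangle^j(Y)$ is onto for $j\le 2(1+p+\dots+p^n)$. We need only $j\le0$.

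**(v) Landweber [L].** A $BP_*BP$-comodule that is finitely presented over $BP_*$ has a finite filtration whose quotients are suspensions of modules $BP_*/I_j$, with $0\le j<\infty$. The theorem and its proof are unchanged when scalars are extended to $\mathbb Z_p$.

## 2. Notation

Fix a prime $p$. In §§2–5, the theories $MU$, $BP$ and $BP\langle n\rangle$ are $p$-completed, and $E$ denotes $BP$ or $MU$. The cohomology of a space of finite type is then the inverse limit of the compact cohomology groups of its skeleta. Inverse limits of compact groups are exact, so (iv) holds for such spaces.

Put $\Lambda=BP_*=\mathbb Z_p[v_1,v_2,\dots]$, $v_0=p$ and $I_h=(v_0,\dots,v_{h-1})$. The coefficients of the $p$-series $[p](t)$ in degrees less than $p^h$ generate $I_h$. Modulo $I_h$, the series $[p](t)$ is a power series in $t^{p^h}$.

Let $T$ be a torus of rank $r$, and let $T[p]$ be its subgroup of elements of order dividing $p$. Choose a basis $L_1,\dots,L_r$ of its character group $T^*$. Write $e(V)$ for the Euler class of a complex representation $V$, and set
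$$x_i=e(L_i),\qquad R=E^*(BT)=E^*[[x_1,\dots,x_r]],\qquad J=(x_1,\dots,x_r).$$
Power series rings are understood in the graded sense.

A $T$-manifold $X$ is **admissible** if it is closed, its isotropy groups are finite $p$-groups, and it is equipped with an invariant complex structure on $TX\oplus\mathbb R^k$ for some $k$. Components may have different dimensions. Admissibility passes to fixed sets, to products with unit spheres $S(V)$, and to quotients by freely acting subtori.

An admissible $X$ is a finite $T$-CW complex. We write $X_T=ET\times_TX$. Both $E^*(X_T)$ and $E_*(X_T)$ are $R$-modules. We use two standard facts.

**Localization.** For each cell $T/H\times D^k$ of a finite $T$-CW pair, choose a character trivial on $H$. The product of their Euler classes annihilates the Borel homology and cohomology of the pair. This follows by induction on the cells.

**Gysin sequence.** There is an exact sequence of $R$-modules
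$$E_*((X\times S(V))_T)\to E_*(X_T)\xrightarrow{e(V)}E_*(X_T)\xrightarrow{\ \tau\ }E_*((X\times S(V))_T).$$

For a prime ideal $\mathfrak p$ of $R$, put
$$S_{\mathfrak p}=\{\chi\in T^*: e(\chi)\in\mathfrak p\}.$$
This is a subgroup of $T^*$. If $p\nmid a$, then $e(\chi^a)$ is a unit multiple of $e(\chi)$. Hence $T^*/S_{\mathfrak p}$ has no torsion prime to $p$.

## 3. Finite free resolutions

In this section $E=BP$. For an admissible $X$, put
$$N(X)=BP^*(X_T),\qquad N_n(X)=BP\langle n\rangle^*(X_T),$$
and let $R_n=\mathbb Z_p[v_1,\dots,v_n][[x_1,\dots,x_r]]$.

The ring $R_n$ is Noetherian and graded local, and its maximal homogeneous ideal is generated by a regular sequence. For a finite subgroup $H\subset T$, the space $BH$ is an iterated circle bundle over $BT$. Gysin sequences and induction on cells therefore show that $N_n=N_n(X)$ is finitely generated over $R_n$.

There are exact sequences
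$$N_n^{j+2p^n-2}\xrightarrow{v_n}N_n^j\to N_{n-1}^j\xrightarrow{\ \delta\ }N_n^{j+2p^n-1}\xrightarrow{v_n}N_n^{j+1}.\tag{1}$$
Call $X$ **regular** if $v_n$ is injective on $N_n$ for all large $n$. Equivalently, $N_n\to N_{n-1}$ is onto for all large $n$. The relation between such conditions and projective dimension goes back to Johnson and Wilson [JW].

**Lemma 3.1.** If $X$ is regular, then $N(X)=\varprojlim N_n(X)$, and $N(X)$ has a finite resolution by finitely generated free $R$-modules.

*Proof.* The first claim follows from $BP=\operatorname{holim}BP\langle n\rangle$, because the tower $(N_n)$ is eventually surjective.

Choose $m$ such that $v_n$ is injective on $N_n$ for $n>m$. Call a tower $(U_n)_{n\ge m}$ of finitely generated graded $R_n$-modules *good* if, for $n>m$, the element $v_n$ is injective on $U_n$ and $U_n/v_n=U_{n-1}$.

Given a good tower, lift a minimal generating set of $U_m$ to $\varprojlim U_n$. This defines a map from a tower of finitely generated free modules, and the map is onto by Nakayama's lemma. The kernel tower is good by the snake lemma. Its maps are onto, so passing to the limit preserves exactness.

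Apply this repeatedly, starting with $(N_n)$. Since $N_m$ has finite projective dimension over $R_m$, we reach a good tower with $U_m=0$. That tower is zero by Nakayama's lemma. ∎

**Lemma 3.2.** Suppose that a subgroup $C\subset T$ of order $p$ acts trivially on $X$, and that $X$ is regular as a manifold with an action of $\bar T=T/C$. Then $X$ is regular as a $T$-manifold. If bars denote the objects associated with $\bar T$, then
$$N=\bar N\otimes_{\bar R}R,\qquad \operatorname{Tor}^{\bar R}_i(\bar N,R)=0\quad(i>0).$$

*Proof.* Choose coordinates in which $C$ lies in the first circle factor. Let $c\in\bar R$ be the Euler class of the character $L_1^p$ of $\bar T$. The projection and $L_1$ embed $T$ in $\bar T\times S^1$. This exhibits $X_T$ as a circle bundle over $X_{\bar T}\times\mathbb{CP}^\infty$ whose Euler class is a unit multiple of
$$f=[p](x)-c\in\bar R[[x]].$$

Suppose that $v_n$ is injective on $\bar N_n$. The module $v_n^{-1}\bar N_n$ has a finite filtration whose quotients are shifts of domains $v_n^{-1}\bar R_n/\mathfrak q$. The series $f$ is nonzero over each of these domains, because the ideal generated by its coefficients contains $v_n$. Hence $f$ is injective on $(v_n^{-1}\bar N_n)[[x]]$, and so on $\bar N_n[[x]]$.

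The Gysin sequence now gives $N_n=\bar N_n[[x]]/f$ for all large $n$. Thus $N_n\to N_{n-1}$ is onto for all large $n$, and $X$ is regular.

In the limit, $f$ is injective on $\bar N[[x]]$, so $N=\bar N[[x]]/f$. Similarly $R=\bar R[[x]]/f$. Let $F_\bullet$ be a resolution of $\bar N$ as in Lemma 3.1. Then $F_\bullet[[x]]$ resolves $\bar N[[x]]$. Since $f$ is injective on that module, $F_\bullet[[x]]/f=F_\bullet\otimes_{\bar R}R$ resolves $N$. ∎

**Proposition 3.3.** Every admissible $T$-manifold is regular.

*Proof.* We induct on the largest order of an isotropy group, for all tori at once. Only finitely many subgroups $C$ of order $p$ have $X^C\ne\emptyset$. By induction and Lemma 3.2, each such $X^C$ is regular as a $T$-manifold. Choose $m$ such that $v_n$ is injective on every $N_n(X^C)$ for $n>m$. If the action is free, this condition is empty.

Let $\Theta_n\subset N_n=N_n(X)$ be the submodule of elements killed by a power of $J$. It is finitely generated over some $R_n/J^k$, so it is bounded above in cohomological degree.

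*Step 1: for $n>m$, the kernel of $v_n$ on $N_n$ lies in $\Theta_n$.* Let $\mathfrak p$ be a prime of $R_n$ not containing $J$. Then $T^*/S_{\mathfrak p}$ is nontrivial and has no torsion prime to $p$, so it maps onto $\mathbb Z/p$. Hence there is a subgroup $C$ of order $p$ on which every character in $S_{\mathfrak p}$ is trivial.

If $H$ does not contain $C$, some character is trivial on $H$ and nontrivial on $C$. Localization therefore gives $N_n(X)_{\mathfrak p}=N_n(X^C)_{\mathfrak p}$. So the kernel of $v_n$ vanishes at every prime not containing $J$, which proves the claim.

*Step 2: the modules $\Theta_n$ are uniformly bounded above.* Choose $b$ such that $\Theta_m$ vanishes in degrees above $b$. We show by induction that the same holds for every $n>m$.

Suppose that $z\in\Theta_n$ is nonzero of maximal degree, and that this degree exceeds $b$. Its image in $\Theta_{n-1}$ vanishes, so $z=v_nz'$ with $\deg z'>\deg z$. For large $k$, the element $v_n$ kills $J^kz'$. Step 1 then gives $z'\in\Theta_n$, contradicting maximality.

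*Step 3.* By Steps 1 and 2, every homogeneous element of $N_n$ killed by $v_n$ has degree at most $b$, or is zero. By (1), such an element is $\delta y$ with $\deg y\le b-2p^n+1$. For large $n$ this degree is negative. By (iv), $y$ then lifts to $BP^*(X_T)$, and hence to $N_n$. So $\delta y=0$. ∎

## 4. A uniform annihilation theorem

Let $X$ be admissible and $r\ge1$. Until the last paragraph of the proof of Theorem 4.4 we work with $E=BP$, and we write $N=N(X)$.

Choose a power $q\ge p$ of $p$ that annihilates all isotropy groups. Let $e$ be the product of the Euler classes of the characters
$$L_1^{a_1}\cdots L_r^{a_r},\qquad 0\le a_i<q,\quad\text{not all $a_i$ divisible by }p.$$
Each of these characters is nontrivial on $T[p]$.

By localization, a power of $e(\chi^q)$ kills $N$ for every character $\chi$. Thus
$$N_{\mathfrak p}\neq0\ \Longrightarrow\ S_{\mathfrak p}\text{ contains all $q$-th powers.}\tag{2}$$

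**Lemma 4.1.** Let $\mathfrak p$ be a prime of $R$ with residue field $\kappa$, and suppose $v_h\notin\mathfrak p$. Then $\operatorname{Tor}_i^R(N,\kappa)=0$ for $i>h+r$.

*Proof.* We may assume $N_{\mathfrak p}\ne0$. By (2), the common kernel $A$ of the characters in $S_{\mathfrak p}$ is a finite $p$-group. Localization gives $N_{\mathfrak p}=N(X^A)_{\mathfrak p}$.

Put $\bar T=T/A$, $Y=(X^A)_{\bar T}$ and $\bar N=BP^*(Y)$. By Proposition 3.3 and repeated use of Lemma 3.2,
$$\operatorname{Tor}^R_i(N,\kappa)=\operatorname{Tor}^{\bar R}_i(\bar N,\kappa).$$
The character group of $\bar T$ is $S_{\mathfrak p}$, so $\bar R\to\kappa$ factors through $\bar R/\bar J=\Lambda$. There is therefore a spectral sequence
$$\operatorname{Tor}^\Lambda_a(U_b,\kappa)\Longrightarrow\operatorname{Tor}^{\bar R}_{a+b}(\bar N,\kappa),\qquad U_b=\operatorname{Tor}_b^{\bar R}(\bar N,\Lambda).$$
The modules $U_b$ are the Koszul homology of $\bar x_1,\dots,\bar x_r$ on $\bar N$, so they vanish for $b>r$. They are finitely presented over the coherent ring $\Lambda$, by Lemma 3.1.

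They are also $BP_*BP$-comodules. To see this, replace $Y$ by its finite skeleta $Y_d$. Under the Thom isomorphisms, the terms of the Koszul complex become the reduced cohomology of Thom spaces of sums of the $\bar L_i$ over $Y_d$. The differentials become alternating sums of maps induced by inclusions. So the Koszul homology groups $U_{b,d}$ are comodules.

By compactness, $U_b=\varprojlim_d U_{b,d}$, and the image of $U_b$ in $U_{b,d}$ is the intersection of the images of the $U_{b,d'}$ for $d'\ge d$. These images are subcomodules. They are bounded below in homological degree uniformly in $d$, since $U_b$ is finitely generated. Their coactions therefore pass to the limit $U_b$.

By (v), $U_b$ is filtered by modules $\Lambda/I_j$. The group $\operatorname{Tor}_a^\Lambda(\Lambda/I_j,\kappa)$ vanishes for $a>j$. If $j>h$, it vanishes for all $a$, because $v_h$ is invertible in $\kappa$. So only terms with $a\le h$ and $b\le r$ can be nonzero. ∎

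The next lemma is an algebraic form of the "blueshift" in Tate cohomology; compare [GS].

**Lemma 4.2.** Suppose $N_{\mathfrak p}\ne0$, $e\notin\mathfrak p$ and $I_h\subset\mathfrak p$. Then $I_{h+r}\subset\mathfrak p+J$.

*Proof.* By (2) and the definition of $e$, every element of $S_{\mathfrak p}$ is a $p$-th power. So $T^*/S_{\mathfrak p}$ is a finite $p$-group of rank $r$.

Let $\chi_1,\dots,\chi_{p^r}$ represent its elements of order dividing $p$, and put $a_i=e(\chi_i)\in J$. Then $[p](a_i)\in\mathfrak p$. For $i\ne j$, the difference $a_i-a_j$ is a unit multiple of $e(\chi_i\chi_j^{-1})$, so it is not in $\mathfrak p$.

Work over $R/I_h$ and write $[p](t)=\varphi(t^{p^h})$. Weierstrass division of $\varphi(t)$ by $\prod_i(t-a_i^{p^h})$ leaves a polynomial remainder $\rho(t)$ of degree less than $p^r$. We have $\rho(a_i^{p^h})=[p](a_i)$, so $\rho$ has $p^r$ distinct roots in the domain $R/\mathfrak p$. Hence its coefficients lie in $\mathfrak p$.

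Modulo $J$, the polynomial $\rho$ is the truncation of $\varphi$ below degree $p^r$. Thus the coefficients of $[p](t)$ in degrees less than $p^{h+r}$ lie in $\mathfrak p+J$. These generate $I_{h+r}$. ∎

Put $D=E_*(BT)$. It is free over $E_*$ on the classes $\beta_j=[\mathbb{CP}^{j_1}\times\dots\times\mathbb{CP}^{j_r}]$. We choose conventions so that $x_i$ lowers $j_i$ by one, and kills $\beta_j$ when $j_i=0$. In particular, $J$ acts locally nilpotently on $D$.

**Lemma 4.3.** A power of $e$ annihilates $\operatorname{Tor}_i^R(N,D)$ for all $i>0$.

*Proof.* We first claim that for each $k\ge0$ there are integers $a,s$ and an element $g\in v_k^a+J$ such that $e^sg$ annihilates $\operatorname{Tor}^R_i(N,-)$ for all $i>k$.

Let $\Omega$ be the $k$-th syzygy in a resolution of $N$ as in Lemma 3.1. Let $\mathfrak a$ be the ideal of elements of $R$ whose action on $\Omega$ factors through a finitely generated free module. It annihilates $\operatorname{Tor}_i^R(N,-)$ for $i>k$. If a prime $\mathfrak p$ contains $\mathfrak a$, then the finitely presented module $\Omega_{\mathfrak p}$ is not free, so
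$$\operatorname{Tor}_{k+1}^R(N,\kappa(\mathfrak p))\ne0.\tag{3}$$

Let $\mathfrak a'=\bigcup_s(\mathfrak a:e^s)$, and let $\mathfrak p$ be a minimal prime over $\mathfrak a'$. Since $e$ is not a zero divisor in $R/\mathfrak a'$, we have $e\notin\mathfrak p$. We show that $v_k\in\mathfrak p+J$. This is clear if $\mathfrak p$ contains every $v_h$. Otherwise let $h$ be least with $v_h\notin\mathfrak p$. By (3) and Lemma 4.1, $k<h+r$, and Lemma 4.2 applies.

Every prime containing $\mathfrak a'+J$ therefore contains $v_k$. So some power $v_k^a$ lies in $\mathfrak a'+J$, which proves the claim.

Now use the chromatic resolution of [MRW]. Put $D_0=D$ and define $D_k$ by the exact sequences
$$0\to D_k\to v_k^{-1}D_k\to D_{k+1}\to0.$$
The element $g$ acts invertibly on $v_k^{-1}D_k$, because $J$ acts locally nilpotently. So a power of $e$ annihilates $\operatorname{Tor}_i^R(N,v_k^{-1}D_k)$ for $i>k$.

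We show by descending induction on $k$ that a power of $e$ annihilates $\operatorname{Tor}_i^R(N,D_k)$ for $i>k$. For large $k$ these groups vanish, since $N$ has finite projective dimension. The inductive step follows from the exact sequence
$$\operatorname{Tor}_{i+1}^R(N,D_{k+1})\to\operatorname{Tor}_i^R(N,D_k)\to\operatorname{Tor}_i^R(N,v_k^{-1}D_k).$$
The case $k=0$ is the lemma. ∎

For $j=(j_1,\dots,j_r)$, consider the closed stably complex manifold
$$X_j=X\times_T(S^{2j_1+1}\times\dots\times S^{2j_r+1})\subset X_T.$$
For either choice of $E$, let $\mathcal P(X)$ be the image of the $R$-linear map
$$E^*(X_T)\otimes_RD\to E_*(X_T),\qquad w\otimes\beta_j\mapsto w\cap[X_j].\tag{4}$$

**Theorem 4.4.** Let $E$ be $BP$ or $MU$, and let $X$ be admissible.

(a) There is a sum $V$ of characters nontrivial on $T[p]$ such that $e(V)E_*(X_T)\subset\mathcal P(X)$.

(b) If $\chi$ is nontrivial on $T[p]$, then $e(\chi)\mathcal P(X)=\mathcal P(X)$.

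(c) If a subgroup $C$ of order $p$ acts trivially, then $E^*(X_T)$ is generated over $R$ by the image of $E^*(X_{T/C})$.

*Proof.* For (b), write $\chi=\chi_0^a$ with $\chi_0$ primitive and $p\nmid a$. The class $e(\chi_0)$ is a coordinate for some basis of $T^*$, so it acts surjectively on $D$. Hence so does $e(\chi)$.

Let $E=BP$. Then (c) follows from Lemma 3.2 and Proposition 3.3. For (a), regard $E$ as a structured associative ring spectrum [BM], and consider the natural pairing
$$(E\wedge Z)^{hT}\wedge_{E^{hT}}E_{hT}\longrightarrow(E\wedge Z)_{hT}$$
for finite pointed $T$-complexes $Z$. It is an equivalence for $Z=S^0$, and so for complex representation spheres, by the Thom isomorphism. Each orbit $T/H$ is a product of unit circles of characters, so $T/H_+$ is built from such spheres by cofibre sequences. The pairing is therefore an equivalence for $Z=X_+$.

Poincaré duality identifies $\pi_*(E\wedge X_+)^{hT}$ with $N$, up to regrading. We obtain a Künneth spectral sequence [EKMM, IV.4.1]
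$$\operatorname{Tor}^R_*(N,D)\Longrightarrow E_*(X_T)$$
with edge map (4). It has finitely many nonzero columns. By Lemma 4.3, a power of $e$ kills the cokernel of (4). This proves (a).

Finally, let $E=MU$. Under the standard ring map $BP\to MU$, Euler classes correspond up to units. As a $BP$-module, $MU$ is a finite-type sum, equivalently product, of suspensions of $BP$. Thus $MU_*(X_T)=MU_*\otimes_{BP_*}BP_*(X_T)$, which gives (a). Also, any finite set of generators of $BP^*(X_T)$ over $BP^*(BT)$ generates $MU^*(X_T)$ over $MU^*(BT)$, which gives (c). ∎

## 5. Geometric generators

From now on $E=MU$. A **special manifold** is a stably complex manifold
$$W_l=W\times_{S^1}S^{2l+1},\qquad l\ge1,$$
where $W$ is an admissible $S^1$-manifold. For a space $Y$ of finite type, let $\mathcal S(Y)\subset E_*(Y)$ be the $\mathbb Z_p$-span of the classes of all maps from special manifolds to $Y$. This subgroup is natural in $Y$.

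For any closed $S^1$-manifold $W$ and any $l\ge1$, the bundle $W\times_{S^1}S^{2l+1}\to\mathbb{CP}^l$ is $SU(l+1)$-equivariant. So $SU(l+1)$ acts nontrivially on each component of the total space, which is psc by (i). In particular, special manifolds are psc.

Suppose first that $T=S^1$, and write $x=x_1$. Let $\mathcal G(X)\subset E^*(X_T)$ be the $\mathbb Z_p$-span of the Gysin classes $f_!(1)$, where $f:W\to X$ runs over equivariant maps from admissible manifolds. It is an $E_*$-submodule.

**Lemma 5.1.** For an admissible $S^1$-manifold $X$,
$$E^*(X_T)=\mathcal G(X)+xE^*(X_T).$$

*Proof.* Consider the Gysin sequence of the circle bundle $\pi:X\to X_T$:
$$E^*(X)\xrightarrow{\pi_!}E^*(X_T)\xrightarrow{\ x\ }E^*(X_T)\xrightarrow{\pi^*}E^*(X).$$
Identify $E^*(X)$ with $E_*(X)$ by Poincaré duality. The map $\pi_!$ sends the class of $U\to X$ to the Gysin class of the induced equivariant map $S^1\times U\to X$, up to sign. Therefore
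$$\ker x\subset\mathcal G(X).\tag{5}$$

Next we show that
$$\mathcal G(X)\cap xE^*(X_T)\subset x\,\mathcal G(X).\tag{6}$$
The class $\pi^*f_!(1)$ is the underlying bordism class of $f:W\to X$. Since $\mathbb Z_p$ is flat over $\mathbb Z$, it suffices to treat a single $f$ whose underlying map extends over a stably complex null-bordism $U$ of $W$. Following Conner and Floyd [CF], form
$$W'=(W\times D^2)\cup(S^1\times U).$$
The circle acts diagonally on the first piece and by translation on the second. The gluing map is $(t,w)\mapsto(tw,t)$.

The stable complex structures and the maps to $X$ fit together to give an equivariant map $f':W'\to X$. The coordinate of $D^2$, extended by the coordinate of $S^1$, is an equivariant map $W'\to L_1$ with transverse zero set $W$. Hence $xf'_!(1)=f_!(1)$, which proves (6).

Now induct on the largest order of an isotropy group. Let $C=T[p]$ and $F=X^C$, which may be empty. If $F$ is nonempty, the lemma holds for $F$ as a $T/C$-manifold. Iterate that statement, note that the Euler class $[p](x)$ of the basic character of $T/C$ is divisible by $x$, and apply Theorem 4.4(c). For every $a$ this gives
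$$E^*(F_T)=\sum_{i=0}^ax^i\mathcal G(F)+x^{a+1}E^*(F_T).$$

Let $w\in E^*(X_T)$. The action on $X\setminus F$ is free, so some $x^aw$ restricts to zero there. Thus $x^aw$ lies in the image of the Gysin map of $F\subset X$, and
$$x^aw=\sum_{i=0}^ax^ig_i+x^{a+1}w',\qquad g_i\in\mathcal G(X).$$
If $a>0$, then (6) gives $g_0=xg$ with $g\in\mathcal G(X)$. By (5), cancelling one factor of $x$ introduces an error in $\mathcal G(X)$. We obtain an equation of the same form with $a-1$ in place of $a$. The case $a=0$ is the lemma. ∎

**Lemma 5.2.** For any torus $T$ of positive rank and any admissible $X$,
$$\mathcal P(X)\subset\mathcal S(X_T)+\ker x_1.$$

*Proof.* Let $T=S^1$. By Lemma 5.1, any $w\in E^*(X_T)$ can be written as $\sum_{i=0}^jx^ig_i+x^{j+1}w'$ with $g_i\in\mathcal G(X)$. The last term caps to zero with $[X_j]$. For $f:W\to X$ we have
$$x^if_!(1)\cap[X_j]=[W_{j-i}\to X_T].$$
This class is special if $i<j$, and it is killed by $x$ if $i=j$.

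In general, write $T=S^1\times T'$, where $S^1$ is the first coordinate circle. The $S^1$-manifold
$$X'=X\times_{T'}\prod_{i\ge2}S^{2j_i+1}$$
is admissible, and $X_j=X'_{j_1}$. The natural map $X'_{S^1}\to X_T$ pulls $x_1$ back to $x$. So $w\cap[X_j]$ is the image of a class in $\mathcal P(X')$, and the circle case applies. ∎

**Theorem 5.3.** For every admissible $X$ there are a finite complex $K$ and a map $K\to X_T$ such that
$$E_*(X_T)=\mathcal S(X_T)+\operatorname{im}E_*(K).$$

*Proof.* We induct on the number of nontrivial subgroups of $T[p]$ that have a fixed point in $X$. If there are none, the action is free and $X_T\simeq X/T$ is a finite complex.

Otherwise, let $A$ be maximal among these subgroups. Let $s$ be its rank, and let $\iota:F=X^A\to X$ be the inclusion. Choose the basis of $T^*$ so that $L_1,\dots,L_s$ restrict to a basis of the character group of $A$, while the other $L_i$ are trivial on $A$. Then $T=T'\times T''$ with $A=T'[p]$.

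By maximality, every isotropy group $H$ of $F$ satisfies $H\cap T[p]=A$. Hence $T''$ acts freely on $F$, and $F_T\simeq(F/T'')_{T'}$. Put
$$\mathcal P=\mathcal P(F/T'')\subset E_*(F_T).$$

By localization and Theorem 4.4(a), there is a sum $V$ of characters of $T$ nontrivial on $A$ whose Euler class $\varepsilon=e(V)$ satisfies
$$\varepsilon E_*(X_T)\subset\iota_*E_*(F_T),\qquad \varepsilon E_*(F_T)\subset\mathcal P.\tag{7}$$
We may assume that $V$ contains $L_1$.

We claim that
$$\mathcal P\subset\varepsilon^3E_*(F_T).\tag{8}$$
Let $H$ be an isotropy group of $F\times S(3V)$. It lies in the kernel of a character nontrivial on $A$, so $H\cap T[p]$ is a proper subgroup of $A$. Thus $H$ has rank less than $s$, and its image in $T'$ does not contain $T'[p]$. So some character of $T'$ is trivial on that image and nontrivial on $T'[p]$.

By localization, a product $\varepsilon'$ of Euler classes of such characters kills $E_*((F\times S(3V))_T)$. By Theorem 4.4(b), $\mathcal P=\varepsilon'\mathcal P$. Hence the map $\tau$ in the Gysin sequence of $3V$ kills $\mathcal P$. This proves (8).

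Combining (7) and (8),
$$\varepsilon^2E_*(X_T)\subset\iota_*\mathcal P\subset\varepsilon^3\iota_*E_*(F_T)\subset\varepsilon^2\iota_*\mathcal P.$$
Therefore $E_*(X_T)=\iota_*\mathcal P+\ker\varepsilon^2$. Since $x_1$ divides $\varepsilon$, Lemma 5.2 and the Gysin sequence give
$$E_*(X_T)=\mathcal S(X_T)+\ker\varepsilon^2=\mathcal S(X_T)+\operatorname{im}E_*((X\times S(2V))_T).$$

The manifold $X\times S(2V)$ is admissible and has no $A$-fixed point. Every subgroup with a fixed point in it also has one in $X$. The induction hypothesis applies to it and completes the proof. ∎

## 6. Proofs of the main theorems

We return to the integral bordism groups $\Omega^U_*$, $\Omega_*^{SO}$ and $\Omega_*^{\mathrm{Spin}}$. A superscript $+$ denotes the subgroup represented by psc manifolds.

After inverting 2, the maps $MSp\to MSpin\to MSO$ are equivalences, and their composite factors through $MU$. Thus for odd $p$ and any space $Y$:

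- the map $\Omega^U_*(Y)\otimes\mathbb Z_p\to\Omega_*^{SO}(Y)\otimes\mathbb Z_p$ is onto;
- the map $\Omega^{\mathrm{Spin}}_*(Y)\otimes\mathbb Z_p\to\Omega_*^{SO}(Y)\otimes\mathbb Z_p$ is an isomorphism.

The inverse of this isomorphism does not preserve psc classes in general, so we need the following lemma.

**Lemma 6.1.** Let $p$ be odd and let $Q=W_l$ be special. For some $k$, the class $2^k[Q]\in\Omega_*^{SO}(Q)$ is represented by a spin psc manifold.

*Proof.* The stable tangent bundle of $Q$ is associated with an equivariant complex vector bundle on $W$, namely the stable tangent bundle of $W$ plus $\mathbb C^{l+1}$. Let $\lambda$ be the determinant of this equivariant bundle.

For a suitable power $q$ of $p$, all isotropy groups act trivially on the fibres of $\lambda^q$. So $\lambda^q$ is pulled back from the hyperplane bundle by a smooth invariant map $\phi:W\to\mathbb{CP}^a$, and we may take $a$ even. Since $q$ is odd, the induced map $Q\to\mathbb{CP}^a$ pulls $w_2(\mathbb{CP}^a)$ back to $w_2(Q)$.

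Choose a closed spin manifold $Z$ with a map to $\mathbb{CP}^a$ that is oriented bordant to $2^k$ copies of the identity. Make this map and the bordism transverse to $\phi$. The fibre product
$$Q\times_{\mathbb{CP}^a}Z=(W\times_{\mathbb{CP}^a}Z)\times_{S^1}S^{2l+1}$$
is oriented bordant over $Q$ to $2^kQ$. Its stable tangent bundle is the pullback of $TQ+TZ-T\mathbb{CP}^a$, so it is spin. It is psc by the observation at the start of §5. ∎

**Theorem 6.2.** Let $\Gamma$ be as in Theorem C. There is a finite subcomplex $K\subset B\Gamma$ such that
$$\Omega_*^U(B\Gamma)=\Omega_*^{U,+}(B\Gamma)+\operatorname{im}\Omega_*^U(K).$$
If $\Gamma$ has no element of order 2, the same holds for $\Omega_*^{SO}$ and $\Omega_*^{\mathrm{Spin}}$.

*Proof.* Choose a torsion-free normal subgroup $\Gamma_0$ of finite index. Put $G=\Gamma/\Gamma_0$ and $Z=\underline E\Gamma/\Gamma_0$. Then $Z$ is a finite $G$-complex and $B\Gamma\simeq Z_{hG}$, so we may take $B\Gamma$ to have finite skeleta. Its bordism groups are finitely generated in each degree. It therefore suffices to find one skeleton $K$ that works after tensoring with $\mathbb Z_p$, for every $p$.

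Let $P$ be a Sylow $p$-subgroup of $G$. The covering $Z_{hP}\to B\Gamma$ has degree prime to $p$. By the transfer, it is onto in all three bordism theories after tensoring with $\mathbb Z_p$.

If $\Gamma$ has no element of order $p$, then $P$ acts freely on $Z$. So $Z_{hP}\simeq Z/P$, and the skeleton of dimension $\dim Z$ suffices. Only finitely many primes remain, and we may treat them separately.

Fix such a prime. Replace $Z$ by an equivalent finite simplicial $P$-complex and embed it in a unitary representation of $P$. Choose a compact smooth invariant neighbourhood that retracts equivariantly onto $Z$, and let $Y$ be its double. Then $Y$ is a closed stably complex $P$-manifold, and $Z$ is an equivariant retract of $Y$. If $\Gamma$ is finite, one can simply take $Y=Z$ to be a point.

Embed $P$ in $U(d)$, let $T\subset U(d)$ be a maximal torus, and put
$$X=U(d)\times_PY.$$
The isotropy groups of the left $T$-action embed in $P$. Trivializing the tangent bundle of $U(d)$ by right translations shows that $X$ is equivariantly stably complex. Thus $X$ is admissible.

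The map $X_T\to Y_{hP}$ is, up to homotopy, the flag bundle of a complex vector bundle. It is onto in complex bordism by the projective bundle theorem. Hence
$$\Omega_*^U(X_T)\otimes\mathbb Z_p\to\Omega_*^U(B\Gamma)\otimes\mathbb Z_p$$
is onto. By Theorem 5.3, the target is spanned by special classes and classes from a finite skeleton. This proves the complex case.

If $\Gamma$ has no element of order 2, then $p$ is odd. The oriented case follows from the surjectivity noted at the start of this section. The spin case follows from the isomorphism noted there, together with Lemma 6.1. ∎

**Proof of Theorem C.** Take $K$ as in Theorem 6.2. Let $u:M\to B\Gamma$ be the classifying map, and assume $n=\dim M\ge5$.

In cases 1 and 2,
$$u_*[M]\in H_n^+(B\Gamma)+\operatorname{im}H_n(K).$$
The last term vanishes for $n>\dim K$, and then $M$ is psc by (ii).

For case 3, let $\beta\in ko_8$ be the class of $B$. The subgroup $ko_*^+(B\Gamma)$ is closed under multiplication by $\beta$. Consider the graded $\mathbb Z[\beta]$-module
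$$\mathcal Q=\bigl(ko_*^+(B\Gamma)+\operatorname{im}ko_*(K)\bigr)\big/ko_*^+(B\Gamma).$$
It is finitely generated, because $K$ is finite and $ko_*$ is finitely generated over the Noetherian ring $\mathbb Z[\beta]$. Its $\beta$-power torsion submodule is therefore finitely generated and killed by a single power of $\beta$. So that submodule vanishes in all large degrees.

By Theorem 6.2, the class $u_*[M]$ defines an element of $\mathcal Q_n$. If $M\times B^k$ is psc, this element is killed by $\beta^k$. It is therefore zero once $n$ exceeds a bound depending only on $\Gamma$. Then $u_*[M]\in ko_n^+(B\Gamma)$, and $M$ is psc by (ii). ∎

**Proof of Theorem A.** A metric of positive scalar curvature lifts to the universal cover. Conversely, suppose that $\widetilde M$ is psc. Since $|G|$ is odd, $M$ is orientable, and $M$ is spin exactly when $\widetilde M$ is. The non-spin case is Theorem C(2).

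Suppose that $M$ is spin, of dimension $n$. The group $\widetilde{KO}_n(BG)$ consists of odd torsion, while $KO_n(\mathbb RG)$ has no odd torsion. So the Rosenberg index of $M$ in $KO_n(\mathbb RG)$ is the image of its ordinary index $\alpha(M)\in KO_n$. Restricting to the trivial group gives $\alpha(\widetilde M)=|G|\,\alpha(M)$.

The left side vanishes because $\widetilde M$ is psc. Since $KO_n$ has no odd torsion, $\alpha(M)=0$, and so the Rosenberg index vanishes. By [RS], some $M\times B^k$ is psc. Theorem C(3) completes the proof. ∎

**Proof of Corollary B.** If the Sylow 2-cover is psc, then so is the universal cover. In large dimensions, Theorem A shows that the Sylow $p$-covers are psc for all odd $p$. Now apply (iii). The converse is clear.

For the last assertion, vanishing of the Rosenberg index passes to finite covers. If the Sylow 2-subgroup is cyclic or generalized quaternion, then the Sylow 2-cover is psc by [BGS]. ∎
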